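\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm,fullpage}

\newcommand\bZ{\mathbb Z}
\newcommand\bR{\mathbb R}
\newcommand\bT{\mathbb T}
\newcommand\bE{\mathbb E}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cA{\mathcal A}
\newcommand\beq{\begin{equation}}
\newcommand\eeq{\end{equation}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title{Exact Transport of Topological Charge and Mixing for Sine-Gordon Solutions in Thermal Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We calculate the large-scale space-time fluctuations of topological charge for the Sine-Gordon equation on the line in thermal equilibrium. At every temperature they converge to a Gaussian field whose covariance is expressed through one Mathieu function. In particular, the charge is transported ballistically, with an explicit Drude weight. We also prove that the equilibrium dynamics is mixing of all orders.
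\end{abstract}
\maketitle

\section{Introduction}

For a real solution of the sine-Gordon equation (SG)
\beq\label{SG}
u_{tt}-u_{xx}+\sin u=0
\eeq
the quantity $(u(Q)-u(P))/2\pi$ is called the {\bf topological charge} of the segment $PQ$ in the $(x,t)$-plane. On a horizontal segment it counts kinks minus antikinks. On a vertical one it measures their flux through a point.

The problem of calculating the density of this charge for finite-gap solutions goes back to Dubrovin and Novikov \cite{DubNov}. It was solved by Grinevich and Novikov \cite{GN}. Grinevich and Kaipa \cite{GK} then extracted the answer from the theta-functional formulas, by a multiscale limit which splits elliptic components off the spectral curve. Each pair of negative branch points contributes its wave number with a sign, and these signs label the real tori. The averages of the other standard conservation laws do not depend on the signs \cite{GN2}.

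In many physical applications the solution is in {\bf thermal equilibrium}. This means that its Cauchy data are distributed according to the Gibbs measure $\mu$, formally proportional to
$$
\exp\Bigl(-\beta\int_\bR\bigl[\tfrac12u_t^2+\tfrac12u_x^2+1-\cos u\bigr]dx\Bigr),\qquad \beta>0 .
$$
Such solutions are not finite-gap. Their mean charge is zero, and one wants to know how the charge fluctuates and how it is transported. At a fixed time the transfer operator gives the answer \cite{SSF}, and at low temperature it agrees with the picture of an ideal gas of kinks \cite{CKBT}. The dependence on time has been treated only by physical arguments. Koch and Bastianello \cite{KB} noted that the thermodynamic limit of the finite-gap theory is not understood for SG, and obtained its generalized hydrodynamics as a limit of the quantum Bethe ansatz. On this basis Del Vecchio Del Vecchio, Kormos, Doyon and Bastianello \cite{DKDB} predicted, and checked numerically, that the charge of a long segment $(x,t)$ has variance
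\beq\label{V}
V(x,t)=\int_\bR \rho(\theta)\,|x-v(\theta)t|\,d\theta .
\eeq
Here $\rho$ is the density and $v$ the effective velocity of the kinks and antikinks of rapidity $\theta$. In \cite{KB}, \cite{DKDB} they are defined by a system of nonlinear integral equations. Statements of this type have been proved for hard rods (see \cite{FFGS}), and for the Toda lattice by Aggarwal and Nicoletti \cite{AN}. For SG the Lax operator is not self-adjoint and its coefficients contain white noise. We know of no earlier proof even of the fact that the transport is ballistic.

We prove (\ref{V}) for every $\beta$, together with a functional central limit theorem, and we find $\rho$ and $v$ in closed form (Theorem \ref{th1}). Put
\beq\label{W}
W(u,y)=2e^{\theta}\cos\frac{y-u}2+2e^{-\theta}\cos\frac{y+u}2 ,
\eeq
and let $\Lambda(\beta,\theta)$ be the largest eigenvalue of the integral operator with kernel $e^{\beta W(u,y)}$ on $L^2(0,4\pi)$. As a function of $\theta$ it solves a modified Mathieu equation. Then
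\beq\label{rhov}
\rho=\frac{4\,\partial_\beta\Lambda}{\Lambda^3},\qquad v=\frac{\partial_\theta\Lambda}{\beta\,\partial_\beta\Lambda}.
\eeq

We also prove that the space-time translations are mixing of all orders with respect to $\mu$ (Theorem \ref{th2}). Ergodicity in time for nonlinear wave equations on the line was conjectured by McKean and Vaninsky \cite{MV}, and proved for the sinh-Gordon equation by McKean \cite{McK}. The closest recent work is that of Zhang and Liu \cite{ZL} on KdV with white noise data. They also reduce mixing to the ergodicity of a spectral deformation.

Our tool is a family of B\"acklund transformations which preserve $\mu$. Bianchi's permutability formula splits the charge into almost orthogonal {\bf basic charges}, attached to intervals of rapidities. They replace the signed terms of the finite-gap formula. We subdivide the intervals until each carries a bounded number of kinks in the region of observation, and at that scale the calculation is explicit. Two ingredients have a history. Kernels like $e^{\beta W}$ occur in Whittaker's integral equations for Mathieu functions \cite{WW}, and their relation to B\"acklund transformations is familiar from the Toda chain \cite{PG}. The invariance of $\mu$ is an analogue of Burke's theorem, and its proof by reversing a diffusion follows a known pattern; see \cite{OY}, \cite{OC}, \cite{CS}. For stochastic calculus we refer to \cite{RY}.

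\section{Continuous Sine-Gordon Solutions and B\"acklund Transforms}

Our fields take values in $\bT=\bR/4\pi\bZ$, and increments are calculated with continuous lifts to $\bR$. We write $P=(x,t)$, $|P|=|x|+|t|$ and $u(x)=u(x,0)$. The Cauchy data are a continuous function $u(x)$ and a continuous primitive $p(x)$ of $u_t(x,0)$, with $p(0)=0$. The {\bf data on an interval} are the values of $u$ and the increments of $p$ there. By Picard iteration the equation
\beq\label{Duh}
u(x,t)=\frac{u(x+t)+u(x-t)+p(x+t)-p(x-t)}2-\frac12\int_0^t\!\int_{x-t+s}^{x+t-s}\sin u(x',s)\,dx'ds
\eeq
has a unique continuous solution, and $u(x,t)$ depends only on the data on $[x-|t|,x+|t|]$. This identifies the space of data with the space $\Omega$ of continuous weak solutions of (\ref{SG}). The identification is a homeomorphism for locally uniform convergence.

We put $(T_Qu)(P)=u(P+Q)$ and $(Ju)(P)=u(-P)$. The increment of $u$ along an oriented segment $S$ is denoted by $G_S(u)$. A vector $P$ in place of $S$ stands for the segment from $0$ to $P$.

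The function (\ref{W}) is symmetric, and changes sign when one argument is shifted by $2\pi$. It satisfies
\beq\label{Wid}
\begin{gathered}
W_{uu}=W_{yy}=-W/4,\qquad W_{uy}=\partial_\theta W/4,\qquad \partial^2_\theta W=W,\\
W_y^2-W_u^2=2(\cos u-\cos y),\qquad W_u^2+(\partial_\theta W)^2/4=2(\cosh2\theta-\cos u).
\end{gathered}
\eeq
A continuous field $y$ is a {\bf $\theta$-transform} of $u\in\Omega$ if, in the sense of distributions,
\beq\label{BT}
y_x=u_t+W_y(u,y),\qquad y_t=u_x+W_u(u,y).
\eeq
This is the classical B\"acklund transformation. It is invariant under $(u,y)\mapsto(-u,-y)$ and $(u,y)\mapsto(u+2\pi,y+2\pi)$. Unless stated otherwise, the positive constants $C,c$ may depend on $\beta$ and on a compact set containing the finite rapidities in use.

If $y,y'$ are $\theta$- and $\theta'$-transforms of $u$, then $D=(y-y')/4$ is of class $C^1$, with $|\nabla D|\le C(|\sin D|+|\theta-\theta'|)$. By Gronwall's inequality, for $S,P,Q$ in a ball of radius $R$,
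\beq\label{Gron}
|G_S(y)-G_S(y')|+|\sin D(Q)|\le C_R\bigl(|\sin D(P)|+|\theta-\theta'|\bigr).
\eeq

\begin{lemma}\label{LBT}
i) Every $u\in\Omega$ has a unique $\theta$-transform $y$ with a prescribed value at a prescribed point. It belongs to $\Omega$ and depends continuously on $u$, $\theta$ and this value. Its Cauchy data $(y,p^y)$ satisfy
\beq\label{ODE}
dy=dp+W_y\,dx,\qquad dp^y=du+W_u\,dx .
\eeq
Moreover, $u+2\pi$ is a $\theta$-transform of $y$, and $Ju$ is a $\theta$-transform of $Jy$.

ii) The form $\omega[y]=\frac14(W\,dx-\partial_\theta W\,dt)$ is closed. Two $\theta$-transforms of $u$ satisfy
\beq\label{sin}
d\sin\frac{y_1-y_2}4=-\frac{\omega[y_1]+\omega[y_2]}2\,\sin\frac{y_1-y_2}4,\qquad |G_S(y_1)-G_S(y_2)|\le4\pi .
\eeq
The map $g_P:y(0)\mapsto y(P)$ is a M\"obius transformation of the variable $e^{iy/2}$, and $g_P'(y(0))=\exp(-\int_0^P\omega[y])$.

iii) Let $y$ be a $\theta$-transform of $u$, and let $w$ be a $\theta'$-transform of $y$, with $\theta'\ne\theta$. Then the field $y'$ defined by
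\beq\label{Bi}
\tan\frac{y-y'}4=\tau\tan\frac{w-u}4,\qquad \tau=\tanh\frac{\theta'-\theta}2,
\eeq
is a $\theta'$-transform of $u$.
\end{lemma}

\begin{proof}
Let $u$ be smooth. B\"acklund's theorem states that (\ref{BT}) is compatible and that $y$ solves SG, and iii) is Bianchi's permutability theorem (see \cite{RS}). The two symmetries in i) are checked by substitution. For $e^{iy/2}$ the equations (\ref{BT}) are Riccati equations, so $g_P$ is a M\"obius map. By (\ref{Wid}) the linearization of (\ref{BT}) is $d(\delta y)=-\omega[y]\,\delta y$. This gives the formula for $g_P'$ and the closedness of $\omega[y]$. Every $f(y)=a\cos\frac y2+b\sin\frac y2$ satisfies
$$
(f(y_1)-f(y_2))\cos\frac{y_1-y_2}4=2(f'(y_1)+f'(y_2))\sin\frac{y_1-y_2}4 .
$$
Taking $f=W_y$ and $f=W_u$ we get the equation in (\ref{sin}). It shows that two distinct transforms never meet, whence the inequality.

For general $u$, approximate its data by smooth ones. By (\ref{ODE}) the data of $y$ converge, so $y$ converges in $\Omega$. All the statements, in integrated form, pass to the limit. Uniqueness follows from (\ref{Gron}).
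\end{proof}

\section{Gibbs Measure and Stationary Transforms}

Let $\psi>0$ be the ground state of the operator
$$
\cL=-\frac1{2\beta}\partial_u^2+\beta(1-\cos u)
$$
on $\bT$, with eigenvalue $E>0$ and $\int_\bT\psi^2=1$. It is even, $2\pi$-periodic and not constant. Put $b=\psi'/(\beta\psi)$. The {\bf Gibbs measure} $\mu$ on $\Omega$ is the law of the solution with Cauchy data
\beq\label{Gibbs}
du=b(u)\,dx+\beta^{-1/2}d\xi_1,\qquad dp=\beta^{-1/2}d\xi_2 .
\eeq
Here $\xi_1,\xi_2$ are independent Brownian motions in the variable $x$, and $u(x)$ is stationary with density $\psi^2$. By the Feynman--Kac formula this is the infinite volume limit of the measure in the Introduction. We write $\bE$ for expectation, $\|\cdot\|_q$ for the norm in $L^q(\mu)$, and $\|\cdot\|=\|\cdot\|_2$.

Let $\cF_a$ be the $\sigma$-algebra generated by the data on $(-\infty,a]$. Given $u(a)$, it is independent of the data on $[a,\infty)$. The standard bounds for the transition density of a diffusion on a circle give the following property.

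\smallskip
\noindent (M) {\it For $r\ge1$, the joint law of the data on $(-\infty,a]$ and on $[a+r,\infty)$ has a density with respect to the product of its marginals. This density lies between $c$ and $C$, and differs from $1$ by at most $Ce^{-cr}$.}
\smallskip

In particular the translations in $x$ are mixing and $\bigcap_a\cF_a$ is trivial. The next fact is standard (cf.\ \cite{MV}); we recall the argument for circle-valued fields.

\begin{lemma}
The measure $\mu$ is invariant under all $T_Q$, under $J$, and under $u\mapsto-u$ and $u\mapsto u+2\pi$.
\end{lemma}

\begin{proof}
Only the translations in $t$ need a proof. For $L$-periodic data, let $\mu_0$ be the law of a Brownian loop in $\bT$ and an independent white noise, both with variance $1/\beta$ per unit length. Write $u$ as a linear function of $x$ plus a periodic one, and let $\Pi_n$ act on the periodic part as the Fej\'er mean. The equation $u_{tt}-u_{xx}+\Pi_n\sin\Pi_nu=0$ is the product of a finite-dimensional Hamiltonian system and of free oscillators. By Liouville's theorem it preserves $\exp(\beta\int_0^L\cos\Pi_nu\,dx)\,\mu_0$.

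On continuous periodic functions the $\Pi_n$ are contractions converging strongly to the identity. By (\ref{Duh}) and Gronwall's inequality the solutions converge locally uniformly. Hence SG preserves $\exp(\beta\int_0^L\cos u\,dx)\,\mu_0$. After normalization, the law of the data on a fixed interval converges in variation to that of $\mu$ as $L\to\infty$. The finite speed of propagation completes the proof.
\end{proof}

Let $K=K_\theta(u,y)=e^{\beta W}$. The identities (\ref{Wid}) give
\beq\label{inter}
\cL_uK=\cL_yK,\qquad \partial_\theta^2K=(8\beta\cL_u+16\beta^2\sinh^2\theta)K .
\eeq
Thus the symmetric operator with kernel $K$ commutes with $\cL$, and $\psi$ is one of its eigenfunctions. Since $K$ and $\psi$ are positive, the eigenvalue is the largest one, $\Lambda$. It is simple, hence smooth in $(\beta,\theta)$. It is even in $\theta$, and
\beq\label{Mathieu}
\partial_\theta^2\Lambda=(16\beta^2\sinh^2\theta+8\beta E)\Lambda .
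\eeq
Therefore $\Lambda$ increases strictly to infinity for $\theta>0$. We introduce the probability density $m=\psi(u)K(u,y)\psi(y)/\Lambda$ on $\bT^2$. First order perturbation theory gives
\beq\label{kappa}
\kappa:=\frac14\iint Wm=\frac{\partial_\beta\Lambda}{4\Lambda},\qquad
\nu:=\frac14\iint(\partial_\theta W)\,m=\frac{\partial_\theta\Lambda}{4\beta\Lambda}.
\eeq
The shift $y\mapsto y+2\pi$ shows that $4\Lambda\kappa=\iint\psi(u)\psi(y)W\sinh(\beta W)>0$. The functions (\ref{rhov}) are $\rho=16\kappa/\Lambda^2>0$ and $v=\nu/\kappa$. The function $v$ is smooth, odd, and positive for $\theta>0$. We put
$$
\ell_\theta(P)=\kappa x-\nu t=\kappa\,(x-vt).
$$

Let $y$ be a $\theta$-transform such that $y(a)$ is $\cF_a$-measurable. By (\ref{ODE}) and (\ref{Gibbs}), the pair $(u(x),y(x))$, $x\ge a$, is the diffusion on $\bT^2$ with generator
$$
\cA=\frac1{2\beta}(\partial_u^2+\partial_y^2)+b(u)\partial_u+W_y\partial_y .
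$$
Its drift is $(2\beta)^{-1}\nabla\log m+X/2$, where $X=(b(u)-W_u,\;W_y-b(y))$. By (\ref{inter}),
$$
\operatorname{div}(mX)=2\Lambda^{-1}\psi(u)\psi(y)(\cL_u-\cL_y)K=0 .
$$
So $m$ is the unique invariant density, and reversing $x$ in the stationary diffusion changes the sign of $X$. The reversed drift is $(W_u,b(y))$. In other words, {\it reversing $x$ has the same effect as exchanging $u$ and $y$}.

Since $\cA$ is elliptic, the equation $\cA h=\iint fm-f$ has a smooth solution for every smooth $f$, and $h$ may be taken smooth in $\theta$ if $f$ is. We call $h$ the {\bf corrector} of $f$.

\begin{lemma}\label{LB}
i) If $y_1,y_2$ are $\theta$-transforms and $y_1(a),y_2(a)$ are $\cF_a$-measurable, then
\beq\label{sync}
\bE\Bigl[\,\Bigl|\sin\frac{y_1(x)-y_2(x)}4\Bigr|\;\Big|\;\cF_a\Bigr]\le Ce^{-c(x-a)},\qquad x\ge a .
\eeq

ii) Up to null sets there is a unique $\theta$-transform $B_\theta u$ whose value at $x$ is $\cF_x$-measurable for every $x$. It is jointly measurable in $(\theta,u)$. The map $B_\theta$ commutes with all $T_Q$, with $u\mapsto-u$ and with $u\mapsto u+2\pi$.

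iii) The map $B_\theta$ preserves $\mu$, and $B_\theta^{-1}=JB_\theta J$. In particular $(B_\theta^{-1}u)(x)$ depends only on the data on $[x,\infty)$.

iv) Let $y=B_\theta u$ and $w=B_{\theta'}y$. At any point the triple $(u,y,w)$ has density
\beq\label{three}
\frac{\psi(u)K_\theta(u,y)K_{\theta'}(y,w)\psi(w)}{\Lambda(\theta)\Lambda(\theta')}.
\eeq
If $\theta'\ne\theta$, then (\ref{Bi}) holds almost surely with $y'=B_{\theta'}u$.
\end{lemma}

\begin{proof}
{\em i}) Apply It\^o's formula to the corrector of $W/4$. It shows that $\int_a^x\omega[y_j]$ is the sum of $\kappa(x-a)$, a bounded term, and a continuous martingale with bracket at most $C(x-a)$. So this integral exceeds $\kappa(x-a)/2$ outside an event of conditional probability at most $Ce^{-c(x-a)}$. Now use (\ref{sin}).

{\em ii}) By (\ref{sync}) the transforms with $y(-n)=0$ converge almost surely as $n\to\infty$, and this defines $B_\theta u$. Letting $a\to-\infty$ in (\ref{sync}) gives uniqueness. Uniqueness implies all the commutation relations except the one with $T=T_{(0,t)}$.

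The field $TB_\theta u$ is a $\theta$-transform of $Tu$. Its value at $x-2|t|$ depends on the data of $u$ on $(-\infty,x-|t|]$, hence on the data of $Tu$ on $(-\infty,x]$. By (\ref{ODE}) the same is true for its value at $x$. Since $Tu$ has law $\mu$, uniqueness applies again.

{\em iii}) For $y=B_\theta u$ the process $(u(x),y(x))$ is the stationary diffusion with generator $\cA$. It therefore has the same law as $(y(-x),u(-x))$. By (\ref{ODE}), a field and its transform are determined by their restrictions to $t=0$. By Lemma \ref{LBT} the pairs $(u,y)$ and $(Jy,Ju)$ then have the same law. Thus $y$ has law $\mu$, and $Ju=B_\theta JB_\theta u$.

{\em iv}) The value $u(0)$ depends on the data of $y$ on $[0,\infty)$, and $w(0)$ on the data of $y$ on $(-\infty,0]$. So they are independent given $y(0)$, which proves (\ref{three}). The field $y'$ defined by (\ref{Bi}) is a $\theta'$-transform of $u$, and $y'(x)$ is $\cF_x$-measurable. Hence it is $B_{\theta'}u$.
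\end{proof}

We now have two stationary $\theta$-transforms of $u$:
$$
y^+=B_\theta u,\qquad y^-=B_\theta^{-1}u+2\pi .
$$
Their values at $0$ are independent given $u(0)$. So the triple $(u,y^+,y^-)(0)$ has density
\beq\label{pm}
\frac{\psi(y^+)\,\psi(y^-)\,K(u,y^+)}{\Lambda^2\,K(u,y^-)} .
\eeq
Write $\max g_P'=(1+r)/(1-r)$ with $0\le r<1$, and put $\Gamma_\theta(P)=-\bE\log(1-r^2)$.

\begin{lemma}\label{LLy}
i) As $|P|\to\infty$, we have $\int_0^P\omega[y^\pm]=\pm\ell_\theta(P)+o(|P|)$ in $L^1(\mu)$.

ii) For fixed $P$ and $L=2^j\to\infty$, we have $\Gamma_\theta(LP)/L\to|\ell_\theta(P)|$, locally uniformly in $\theta$.
\end{lemma}

\begin{proof}
{\em i}) The forms $\omega[y^\pm]$ are bounded, closed and stationary. By (\ref{kappa}) their means are $\pm d\ell_\theta$. For horizontal segments the claim is the ergodic theorem. Along the $t$-axis the averages converge in $L^1$ to some random variable. By closedness, the integrals over $\{0\}\times[0,t]$ and $\{x\}\times[0,t]$ differ by at most $C|x|$. So the limit is invariant under translations in $x$, and equals its mean. A general $P$ is reached by one horizontal and one vertical segment.

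{\em ii}) The map $g_P$ is induced by a matrix $\hat g_P\in SL(2,\bR)$ acting on the directions $e(y)=(\cos\frac y4,\sin\frac y4)$, and $g_P'(y)=|\hat g_Pe(y)|^{-2}$. Its operator norm satisfies $|\hat g_P|^2=(1+r)/(1-r)$. Hence $\Gamma_\theta(P)$ differs from $\bE\log|\hat g_P|^2$ by at most $\log4$. Expanding unit vectors in the basis $e(y^\pm(0))$ we get
$$
0\le\log|\hat g_P|^2-\max_\pm\int_0^P\omega[y^\pm]\le\log4-2\log\Bigl|\sin\frac{y^+(0)-y^-(0)}4\Bigr| .
$$
The right side is integrable by (\ref{pm}), so i) gives the convergence for each $\theta$. The functions $L^{-1}\bE\log|\hat g_{LP}|^2$ are continuous in $\theta$, and do not increase with $j$ by subadditivity. Dini's theorem gives the uniformity.
\end{proof}

\section{Basic Charges and their Variance in Two Special Cases}

Put $B_{\pm\infty}u=\pm u$ and $R_\theta F=F\circ B_\theta$. The operators $R_\theta$ are isometries of every $L^q(\mu)$. For an interval $I=[\theta,\theta']\subset[-\infty,\infty]$ we define the {\bf basic charge} of a segment $S$ by
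\beq\label{basic}
n_I(S)=\frac{R_{\theta'}G_S-R_\theta G_S}{4\pi}.
\eeq
It is additive in $I$ and along broken lines, and its law does not change when $S$ is translated. For $I=[-\infty,\infty]$ it is the topological charge $G_S/2\pi$.

\begin{lemma}\label{Lorth}
i) For $q\ge2$ and $N\ge\max(1,|P|)$, with $C_q$ independent of $I$,
\beq\label{transfer}
\|n_I(P)\|_q\le C_q\bigl(1+\|n_I(3N,0)\|_q\bigr).
\eeq

ii) For all $P$ we have $\|G_P\|_q\le C_q|P|^{1/2}$. Hence the same bound holds for every $n_I(P)$.

iii) If $I,I'$ have disjoint interiors, then for any segments $S,S'$
\beq\label{orth}
|\bE\,n_I(S)\,n_{I'}(S')|\le\|n_I(S)\|+\|n_{I'}(S')\| .
\eeq
\end{lemma}

\begin{proof}
{\em i}) In $n_I(P)$ replace each $B_\theta u$ with finite $\theta$ by the $\theta$-transform vanishing at the origin. The resulting variable $Y$ differs from $n_I(P)$ by at most $2$, by (\ref{sin}). It is odd in $u$ and depends only on the data on $[-N,N]$. Let $Y'=Y\circ T_{(3N,0)}$. The charge of the boundary of a parallelogram is zero, so
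$$
\|Y-Y'\|_q\le4+2\|n_I(3N,0)\|_q .
$$
By (M), $\bE|Y-Y'|^q\ge c\,\bE|Y-Y''|^q$, where $Y''$ is an independent copy of $Y$. Since $Y''$ is symmetric, $\bE|Y-Y''|^q\ge\frac12\bE|Y|^q$.

{\em ii}) A primitive $f$ of $\psi^{-2}$ is bi-Lipschitz, and $f(u(x))$ has martingale increments with bounded bracket density. This proves the bound for horizontal $P$. For other $P$ use (\ref{transfer}) if $|P|\ge1$, and (\ref{Duh}) if $|P|\le1$.

{\em iii}) For $\tau>0$ the relation $\tan D=\tau\tan A$ lifts to a homeomorphism $A\mapsto D$ of $\bR$ fixing all multiples of $\pi/2$. Therefore (\ref{Bi}) implies, for finite $\theta$,
\beq\label{sign}
\bigl|R_\theta R_{\theta'}G_S-G_S-\operatorname{sgn}(\theta'-\theta)\,(R_\theta G_S-R_{\theta'}G_S)\bigr|\le4\pi .
\eeq
For $\theta'=\pm\infty$ this is trivial. For $\theta'=\theta$ it follows from (\ref{sin}), because $B_\theta^2u$ and $u+2\pi$ are both $\theta$-transforms of $B_\theta u$.

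Suppose that $I$ lies to the left and $I'$ to the right of $\theta$, and write $n=n_I(S)$, $n'=n_{I'}(S')$. By (\ref{sign}),
$$
R_\theta n=n+e,\qquad R_\theta n'=-n'+e',\qquad |e|,|e'|\le2 .
$$
So $\bE\,nn'=\bE\,(R_\theta n)(R_\theta n')=-\bE\,nn'+\bE\,ne'+\bE\,eR_\theta n'$, which gives (\ref{orth}).
\end{proof}

We calculate the variance of the basic charges in two special cases. In the first one the segment is fixed and the interval is short. For $I=[\theta,\theta']$ with $\theta'=\theta+\varepsilon$ we write
$$
y=B_\theta u,\qquad y'=B_{\theta'}u,\qquad D=(y-y')/4 .
$$
Change the variable $w$ to $y'$ in (\ref{three}) by means of (\ref{Bi}). We find that the density of $(u,y,y')$ at any point is
\beq\label{dens}
\frac{\psi(u)K_\theta(u,y)K_{\theta'}(y,w)\psi(w)}{\Lambda(\theta)\Lambda(\theta')}\cdot\frac{\tau}{\sin^2D+\tau^2\cos^2D}\le\frac{C\varepsilon}{\sin^2D+\varepsilon^2}.
\eeq
Together with (\ref{Gron}) this gives
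\beq\label{small}
\bE\sin^2D\le C\varepsilon,\qquad \|n_I(P)\|^2\le C_R\,\varepsilon\quad\mbox{for } |P|\le R .
\eeq

\begin{lemma}\label{Lshort}
For fixed $P$, locally uniformly in $\theta$,
$$
\lim_{\varepsilon\to0}\varepsilon^{-1}\|n_{[\theta,\theta+\varepsilon]}(P)\|^2=16\,\Gamma_\theta(P)/\Lambda^2 .
$$
\end{lemma}

\begin{proof}
It suffices to consider a sequence of intervals whose ends converge to one point $\theta$. Let $a=-|P|$. The charge $n_I(P)$ is a function of $y(a),y'(a)$ and of the data on $[a,-a]$. These two are independent given $u(a)$, and we integrate over $y(a),y'(a)$ with the help of (\ref{dens}). By (\ref{Gron}), the integrand divided by $\varepsilon$ is bounded.

If $\sin D\ne0$, then $w\to u+2\pi$ as $\varepsilon\to0$. Since $K(u,y)K(y,u+2\pi)=1$, the density (\ref{dens}) divided by $\varepsilon$ tends to $\psi(u)^2/(2\Lambda^2\sin^2D)$. Thus in the limit the data have law $\mu$, and $y,y'$ are two $\theta$-transforms whose values at $a$ are integrated against $dy\,dy'/\sin^2D$. This measure is invariant under M\"obius maps, so we may use the values at $0$ instead. By dominated convergence the limit equals
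$$
\frac1{32\pi^2\Lambda^2}\;\bE\iint_{\bT^2}\frac{(f(y)-f(y'))^2}{\sin^2\frac{y-y'}4}\,dy\,dy',\qquad f(y)=g_P(y)-y .
$$
For $f=\sum f_ke^{iky/2}$ the double integral is $64\pi^2\sum|k||f_k|^2$. For a M\"obius map
$$
f(y)=\mathrm{const}+4\arg\bigl(1-re^{-i(y-y_0)/2}\bigr),
$$
so $|f_k|=2r^{|k|}/|k|$ for $k\neq0$. The double integral is therefore $-512\pi^2\log(1-r^2)$.
\end{proof}

In the second case the interval is arbitrary and the segment is horizontal.

\begin{lemma}\label{Lhor}
i) Let $I_1,\dots,I_k\subset\bR$ be compact intervals with disjoint interiors. As $N\to\infty$, the processes $N^{-1/2}n_{I_j}(Nx,0)$, $x\in\bR$, converge jointly in law to independent Brownian motions with variances $\int_{I_j}\rho\,d\theta$ per unit length.

ii) For $I=[\theta,\theta+\varepsilon]$ we have $\|n_I(N,0)\|_4\le C(1+\sqrt{\varepsilon N})$.

iii) For $I=[\theta,\infty]$ and for $I=[-\infty,-\theta]$ we have $\lim_{\theta\to\infty}\limsup_{N\to\infty}N^{-1}\|n_I(N,0)\|^2=0$.
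\end{lemma}

\begin{proof}
{\em i}) By oddness $\iint W_ym=0$. If $h$ is the corrector of $W_y$, then $y+h(u,y)$ has no drift. Subtracting the formulas for the two ends of $I=[\theta,\theta+\varepsilon]$ we obtain
\beq\label{mart}
n_I(x,0)=\int_0^x\alpha_I\cdot d\xi+r_I(x)-r_I(0),\qquad |\alpha_I|+|r_I|\le C(|\sin D|+\varepsilon).
\eeq
Here $\xi=(\xi_1,\xi_2)$, and $\alpha_I$, $r_I$ are stationary adapted processes. The ergodic theorem and the martingale central limit theorem give a Brownian limit with covariance matrix $\bE\,\alpha_{I_i}\cdot\alpha_{I_j}$. By (\ref{orth}) this matrix is diagonal. In particular $\sigma(I)=\bE|\alpha_I|^2$ is additive in $I$.

By (\ref{mart}) and (\ref{small}),
$$
\bigl|\sqrt{L\sigma(I)}-\|n_I(L,0)\|\bigr|\le C\sqrt\varepsilon .
$$
Divide by $\sqrt{L\varepsilon}$, let $I$ shrink to a point $\theta$, and then let $L=2^j\to\infty$. Lemmas \ref{Lshort} and \ref{LLy} give $\sigma(I)/\varepsilon\to16\kappa/\Lambda^2=\rho(\theta)$. Hence $\sigma(I)=\int_I\rho\,d\theta$.

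{\em ii}) We claim that
\beq\label{cond}
\bE[\sin^2D(x)\mid\cF_a]\le C(\varepsilon+e^{-c(x-a)}),\qquad x\ge a .
\eeq
We may assume $x\ge a+1$. Define $\hat D$ like $D$, but using the two transforms which vanish at $a+1$. By (\ref{sync}), $\bE[\sin^2(D-\hat D)(x)\mid\cF_a]\le Ce^{-c(x-a)}$. The variable $\hat D(x)$ depends only on the data on $[a+1,\infty)$. So by (M) and (\ref{small}),
$$
\bE[\sin^2\hat D(x)\mid\cF_a]\le C\,\bE\sin^2\hat D(x)\le C(\varepsilon+e^{-c(x-a)}).
$$
This proves (\ref{cond}). It follows that $\bE(\int_0^N\sin^2D\,dx)^2\le C\varepsilon N(1+\varepsilon N)$. It remains to apply the Burkholder--Davis--Gundy inequality to (\ref{mart}).

{\em iii}) Here the constants do not depend on $\theta\ge0$. The difference $\delta=B_\theta u-u$ satisfies
$$
d\delta=\bigl(-e^\theta\sin(\delta/2)+\phi\bigr)dx+\beta^{-1/2}(d\xi_2-d\xi_1),
$$
where $\phi$ is an odd function of $(u,y)$ and $|\phi|\le C$. Put $a=2\beta e^\theta$ and $Z=\int_\bT e^{a\cos(\delta/2)}d\delta$. Define $f$ by $f(0)=0$ and $f'=4\pi Z^{-1}e^{-a\cos(\delta/2)}$. Then $|f(\delta)-\delta|\le4\pi$, and by It\^o's formula
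$$
df(\delta)=\phi f'\,dx+\beta^{-1/2}f'\,(d\xi_2-d\xi_1).
$$
In the coordinates $(u,\delta)$ the density $m$ lies between two constant multiples of $Z^{-1}e^{a\cos(\delta/2)}$. Hence $\bE f'^2\le CZ^{-2}$.

The weight $e^{a\cos(\delta/2)}$ decreases with $|\delta|$ on $[-2\pi,2\pi]$. By the Cauchy--Schwarz inequality, with this weight $\int(F-F(0))^2\le4\pi^2\int F'^2$ for every smooth $F$. So $m$ satisfies a Poincar\'e inequality with a constant independent of $\theta$. Consequently $e^{x\cA}$ has norm at most $e^{-cx}$ on the functions of mean zero in $L^2(m)$. The odd function $\phi f'$ has mean zero, and we get
$$
\|n_{[\theta,\infty]}(N,0)\|\le C(1+\sqrt N/Z).
$$
Finally $Z\to\infty$ as $\theta\to\infty$. The other end is treated in the same way, with $\delta=B_{-\theta}u+u$.
\end{proof}

\section{Multiscale Limit}

In this section we show that the basic charge of an interval near $\theta$ travels with velocity $v(\theta)$: very little of it crosses a long segment on which $\ell_\theta$ is small.

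\begin{lemma}\label{Lkey}
Let $0<\gamma\le1$, and let $I\subset\bR$ be a compact interval such that $|\ell_\theta(P)|\le\gamma$ for all $\theta\in I$. Then
$$
\limsup_{N\to\infty}N^{-1}\|n_I(NP)\|^2\le C|I|\sqrt\gamma .
$$
The constant is independent of $\gamma$, and is uniform for $I$ and $P$ in bounded sets.
\end{lemma}

\begin{proof}
Divide $I$ into $2^k$ equal parts $I'$, and let $\Sigma_k$ be the sum of $\|n_{I'}(NP)\|^2$ over these parts. Apply (\ref{orth}) to the two halves of each part. By the Cauchy--Schwarz inequality, $|\Sigma_k-\Sigma_{k+1}|\le2\sqrt{2^{k+1}\Sigma_{k+1}}$. Hence $|\sqrt{\Sigma_k}-\sqrt{\Sigma_{k+1}}|\le2\sqrt{2^{k+1}}$. Summing over the scales we get
\beq\label{dyad}
\|n_I(NP)\|^2\le2\Sigma_k+C\,2^k .
\eeq
Put $A=\gamma^{-1/2}$. For large $N$ we choose $k$ so that the length $\varepsilon$ of the parts satisfies $A\le\varepsilon N\le2A$. Then $2^k\le N|I|\sqrt\gamma$. So it suffices to prove that $\|n_{I'}(NP)\|\le C$ for all parts $I'$ when $N$ is large.

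Let $y,y'$ be the transforms attached to the ends of $I'$. Let $\tilde n(S)$ be the increment along $S$ of the integer nearest to $(y'-y)/4\pi$. It is additive and stationary. For every $S$ we have $|\tilde n(S)-n_{I'}(S)|\le1$, and $\|\tilde n(S)-n_{I'}(S)\|^2\le C\varepsilon$ by (\ref{small}). From (\ref{transfer}) and Lemma \ref{Lhor} ii),
\beq\label{four}
\bE\,\tilde n(NP)^4\le CA^2 .
\eeq

By Lemma \ref{LLy} we can fix $L\ge1/\gamma$ such that $\Gamma_\theta(LP)\le2\gamma L$ for all $\theta\in I$. Since $\tilde n$ is an integer, Lemma \ref{Lshort} gives, for large $N$ and all parts $I'$,
$$
\bE|\tilde n(LP)|\le\bE\,\tilde n(LP)^2\le C\varepsilon(\gamma L+1)\le C\varepsilon\gamma L .
$$
Cut the segment $NP$ into at most $N/L$ translates of $LP$ and one shorter segment. By (\ref{small}) the latter contributes at most $C_L\varepsilon$ to the first moment. Thus for large $N$
\beq\label{one}
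\bE|\tilde n(NP)|\le C\varepsilon\gamma N+C_L\varepsilon\le CA\gamma .
\eeq
By (\ref{four}), (\ref{one}) and H\"older's inequality, $\bE\,\tilde n(NP)^2\le C(A\gamma)^{2/3}(A^2)^{1/3}=C$.
\end{proof}

\section{Calculation of the Fluctuations of Topological Charge}

We reduce the general case to horizontal segments. The rescaled charge is
$$
\chi_N(x,t)=\frac{u(Nx,Nt)-u(0,0)}{2\pi\sqrt N}.
$$
Fix finitely many points $P=(x,t)$, and numbers $\Theta>0$ and $0<\gamma\le1$. Divide $[-\Theta,\Theta]$ into intervals $I_j$, and let $v_j$ be a value of $v$ on $I_j$. We take the intervals so short that $|\ell_\theta(v_jt,t)|\le\gamma$ for $\theta\in I_j$ and for each of our points. Let $S_j$ be the segment from $(N(x-v_jt),0)$ to $NP$. By additivity,
\beq\label{split}
\sqrt N\,\chi_N(P)=\sum_jn_{I_j}(N(x-v_jt),0)+\sum_jn_{I_j}(S_j)+n_{[-\infty,-\Theta]}(NP)+n_{[\Theta,\infty]}(NP).
\eeq
By Lemma \ref{Lorth} the covariances between different terms of the second sum are $O(\sqrt N)$. So Lemma \ref{Lkey} gives
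$$
\limsup_{N\to\infty}N^{-1}\Bigl\|\sum_jn_{I_j}(S_j)\Bigr\|^2\le C_\Theta\sqrt\gamma .
$$
For the last two terms of (\ref{split}) the same upper limit tends to zero as $\Theta\to\infty$, by (\ref{transfer}) and Lemma \ref{Lhor} iii). By Lemma \ref{Lhor} i), the first sum divided by $\sqrt N$ converges, jointly at our points, to a centered Gaussian field. The increment of this field along a vector $(x,t)$ has variance $\sum_j|x-v_jt|\int_{I_j}\rho\,d\theta$.

The integral (\ref{V}) converges. Indeed, $\int\rho\,d\theta<\infty$ by Lemmas \ref{Lorth} ii) and \ref{Lhor} i), and $\rho v=-2\beta^{-1}\partial_\theta(\Lambda^{-2})$ gives
\beq\label{self}
V(0,1)=\int_\bR\rho|v|\,d\theta=\frac4{\beta\Lambda(\beta,0)^2}.
\eeq
Now let $\gamma$ and the mesh tend to zero, and then let $\Theta\to\infty$. We see that the finite-dimensional laws of $\chi_N$ converge to those of a Gaussian field whose increments have variance $V$. Lemma \ref{Lorth} ii) gives $\|\chi_N(P)-\chi_N(Q)\|_q\le C_q|P-Q|^{1/2}$ for all $q$. This implies convergence of moments, and tightness by Kolmogorov's criterion.

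Finally, let $j_t(x)=(u(x,0)-u(x,t))/2\pi$ be the charge which passes through the point $x$ during the time $t$. Then
$$
\frac1{t^2}\int_\bR\bE\,j_t(x)j_t(0)\,dx=\int_\bR\bE\,\bigl(\chi_t(s,1)-\chi_t(s,0)\bigr)\chi_t(0,1)\,ds .
$$
The limit of the left side is called the {\bf Drude weight}; its positivity is the usual definition of ballistic transport. For $t\ge1$ the integrand on the right is at most $Ce^{-c|s|}$ in absolute value, by the moment bound, (M) and the finite speed of propagation. It converges to $\int\rho\,(|v|-|s|)_+\,d\theta$, whose integral over $s$ is $\int\rho v^2d\theta$. We have arrived at our main result.

\begin{theorem}\label{th1}
Let $u$ be the SG solution on the line in thermal equilibrium at any inverse temperature $\beta>0$, and let $\rho$, $v$ be given by (\ref{rhov}). As $N\to\infty$, the field $\chi_N$ converges in law in $C(\bR^2)$, and with all joint moments of its values, to the centered Gaussian field $\chi$ such that $\chi(0,0)=0$ and
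$$
\bE\bigl(\chi(x_0+x,t_0+t)-\chi(x_0,t_0)\bigr)^2=\int_\bR\rho(\theta)\,|x-v(\theta)t|\,d\theta .
$$
In particular
\beq\label{phase}
\lim_{t\to\infty}\frac{\bE\,(u(0,t)-u(0,0))^2}{t}=\frac{16\pi^2}{\beta\Lambda(\beta,0)^2}.
\eeq
The Drude weight of the topological charge exists and equals
$$
\int_\bR\rho\,v^2\,d\theta=\frac4{\beta^2}\int_\bR\frac{(\partial_\theta\Lambda)^2}{\Lambda^3\,\partial_\beta\Lambda}\,d\theta>0 .
$$
\end{theorem}

\section{Insertion of a Kink and Mixing}

A generic $\theta$-transform is close to $y^+$ on one side of a line of velocity $v(\theta)$, and close to $y^-$ on the other side. It may be viewed as an equilibrium solution with one kink inserted. We use such a kink to separate distant observations. Two lemmas are needed.

\begin{lemma}\label{Lerg}
If $F\in L^2(\mu)$ and $F\circ B_\theta=\lambda F$ with $|\lambda|=1$, then $F$ is constant. Hence all positive powers of $B_\theta$ are ergodic.
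\end{lemma}

\begin{proof}
Let $F_x=\bE[F\mid\cF_x]$. Let $\mathcal G_x\subset\cF_x$ be generated by the data of $y=B_\theta u$ on $(-\infty,x]$. Then $\bE[F\mid\mathcal G_x]=\bar\lambda\,F_x\circ B_\theta$. This is a projection of $F_x$ with the same norm as $F_x$. Therefore $F_x\circ B_\theta=\lambda F_x$.

On any half-line $x\ge a$ the martingale representation theorem gives $dF_x=\alpha_1d\xi_1+\alpha_2d\xi_2$. Compose this formula with $B_\theta$. The integrands $\tilde\alpha_j=\alpha_j\circ B_\theta$ are adapted to $\mathcal G_x$, and by (\ref{ODE})
$$
d(\xi_1\circ B_\theta)=d\xi_2+\sqrt\beta\,(W_y-b(y))\,dx,\qquad d(\xi_2\circ B_\theta)=d\xi_1+\sqrt\beta\,(W_u+b(u))\,dx .
$$
Since $\lambda F_x$ is an $\cF_x$-martingale, the drift must vanish. So for almost every $x$, almost surely,
$$
\tilde\alpha_1\,(W_y-b(y))+\tilde\alpha_2\,(W_u+b(u))=0 .
$$
By Lemma \ref{LB} iii), given $\mathcal G_x$ the value $u(x)$ has the positive density $m(\cdot,y)/\psi(y)^2$. Thus the last relation is an identity in $u\in\bT$. Its $2\pi$-periodic part is $\tilde\alpha_2b(u)=\tilde\alpha_1b(y)$. Since $b$ is not constant, $\tilde\alpha_2=0$. Its antiperiodic part at $u=0$ now gives $\tilde\alpha_1\sin(y/2)=0$, so $\tilde\alpha_1=0$. Hence $F_x$ does not depend on $x$. Letting $x\to\pm\infty$ we get $F=\bE F$.
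\end{proof}

Let $z$ have law $\mu$. We denote by $\mu_\theta$ the law of the $\theta$-transform of $z$ whose value at the origin is uniform on $\bT$ and independent of $z$. The next proof is a variant of spectral averaging (cf.\ \cite{SW}).

\begin{lemma}\label{Lac}
If $\mu(A)=0$ for a Borel set $A$, then $\mu_\theta(A)=0$ for almost every $\theta$.
\end{lemma}

\begin{proof}
Let $u$ have law $\mu$, and put $Y=y^+(0)-y^-(0)\in\bT$. We condition on $Y=0$ in two ways.

{\em Step 1.} The field $u$ is a $\theta$-transform of both fields $z^\pm=y^\pm+2\pi$, and each of them has law $\mu$. The value $u(0)$ is a function of the data of $z^+$ on $[0,\infty)$, and also of the data of $z^-$ on $(-\infty,0]$. Moreover, the pair $(u,z^+)$ on $x\le0$ and the pair $(u,z^-)$ on $x\ge0$ are independent given $u(0)$.

So the law of $u$ given $(u,z^+,z^-)(0)$ is described as follows. Take independent Gibbs data $z^+$ on $x\le0$ and $z^-$ on $x\ge0$, with the prescribed values at $0$, and form their $\theta$-transforms starting from $u(0)$. This law is weakly continuous in the three values. If $z^+(0)=z^-(0)$, the two halves form a single Gibbs field $z$, and the density (\ref{pm}) equals $\psi(z(0))^2/\Lambda^2$. Hence for bounded continuous $H$
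\beq\label{first}
\lim_{\varepsilon\to0}\frac1{2\varepsilon}\,\bE\bigl[H\,1_{|Y|\le\varepsilon}\bigr]=\frac{4\pi}{\Lambda^2}\int H\,d\mu_\theta .
\eeq

{\em Step 2.} Write $p$ on $[-1,0]$ as a Brownian bridge plus a linear function of slope $s$. The slope has a Gaussian density $\varphi$ and is independent of the remaining data, which we call $\zeta$. The values $y^+(-1)$ and $y^-(0)$ depend only on $(\theta,\zeta)$; we lift them to $[0,4\pi)$. For fixed $\zeta$, equation (\ref{ODE}) gives $y^+(0)=\Phi(\theta,s,y^+(-1))$, where $\Phi(\theta,s,\eta)$ is smooth and $c\le\Phi_s\le C$. Thus $Y=0$ exactly at the points $s=s_k(\theta)$, $k\in\bZ$, defined by
\beq\label{roots}
\Phi(\theta,s_k,y^+(-1))=y^-(0)+4\pi k .
\eeq
Integrate first over $s$ in (\ref{first}). By dominated convergence,
$$
\frac{4\pi}{\Lambda^2}\int H\,d\mu_\theta=\bE\sum_kH(\zeta,s_k)\,\frac{\varphi(s_k)}{\Phi_s}.
$$
This is an equality of finite measures, so it holds for $H=1_A$. For almost every $\zeta$ the section $\{s:(\zeta,s)\in A\}$ is a null set. It remains to show that, for almost every $\zeta$, preimages of null sets under the maps $\theta\mapsto s_k(\theta)$ are null.

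{\em Step 3.} A measurable function is approximately continuous almost everywhere. By Fubini's theorem, for almost every $\theta$ and $\mu$-almost every $z$, the function $\theta'\mapsto(B_{\theta'}z)(x)$ is approximately continuous at $\theta$. We may take $z=B_\theta u$, since this field has law $\mu$. Formula (\ref{Bi}) and its image under $J$ then show that $y^\pm(x)$ have approximate derivatives in $\theta$, namely
$$
\dot y^\pm(x)=-2\tan\frac{(B_\theta^{\pm2}u)(x)-u(x)}4 .
$$
They are almost surely finite by (\ref{three}). So $s_k$ is approximately differentiable for almost every $(\theta,\zeta)$, and (\ref{roots}) gives
$$
\Phi_s\,\dot s_k=\dot y^-(0)-\Phi_\theta-\Phi_\eta\,\dot y^+(-1).
$$
The last two terms are determined by $\cF_0$ and $y^-(0)$. Given these, $(B_\theta^{-2}u)(0)$ has a density, by the Markov property and (\ref{three}). Hence $\dot s_k\ne0$ for almost every $(\theta,\zeta)$.

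The set where a function is approximately differentiable is a countable union of measurable sets on which it is Lipschitz (\cite{Fed}, 3.1.8). By the area formula, $|\dot s_k|$ has integral zero over the preimage of a null set. So this preimage is null.
\end{proof}

We now prove, by induction on $r$, that
\beq\label{mix}
\bE\prod_{j=1}^rF_j\circ T_{P_j}\to\prod_{j=1}^r\bE F_j\qquad\mbox{as}\quad\min_{i\ne j}|P_i-P_j|\to\infty .
\eeq
By density we may assume that the $F_j$ are real continuous functions of finitely many values of $u$. We call such functions {\bf local}. Take a sequence of configurations $(P_j)$ as in (\ref{mix}), indexed by $n$. It is enough to prove (\ref{mix}) along a subsequence, so we may assume that all the directions $(P_i-P_j)/|P_i-P_j|$ converge.

Since $v$ is continuous and not constant, there is a compact interval $I$ such that, for $\theta\in I$, the form $\ell_\theta$ vanishes at none of the limit directions. After renumbering and translating the points, for large $n$,
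$$
P_1=0,\qquad \ell_\theta(P_j)\le-c|P_j|\quad\mbox{for } j\ge2,\ \theta\in I .
$$
We may also assume that $H_n=\prod_{j\ge2}F_j\circ T_{P_j}$ has a weak-$*$ limit $H$ in $L^\infty(\mu)$. By the induction hypothesis $\bE H=\prod_{j\ge2}\bE F_j$. So we only need to show that $H$ is constant.

By Lemma \ref{Lac} the measure $|I|^{-1}\int_I\mu_\theta\,d\theta$ has a density $h\in L^1(\mu)$. Let $Q=(-L,0)$. Then $(h\circ T_Q)\mu$ is the law of the $\theta$-transform $u$ of a Gibbs field $z$, where $\theta\in I$ and $u(Q)\in\bT$ are chosen uniformly and independently. Let $y^\pm$ now be the stationary transforms of $z$. By (\ref{sin}) and Lemma \ref{LLy} i), in probability,
$$
\log\left|\frac{\sin\frac14(u-y^+)(P)}{\sin\frac14(u-y^-)(P)}\right|=-\ell_\theta(P-Q)+o(|P-Q|).
$$
Using (\ref{Gron}) we conclude that $u-y^-\to0$ near $P_j$, $j\ge2$, as $n\to\infty$. In the same way $u-y^+\to0$ near the origin as $L\to\infty$.

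The field $y^-$ has law $\mu$, and $y^+=U_\theta y^-$, where $U_\theta u=B_\theta^2u+2\pi$. Let $F$ be local, and let $n\to\infty$ in the expectation of $F(u)H_n(u)$. We obtain
$$
\bE\,(h\circ T_Q)\,FH=\frac1{|I|}\int_I\bE\,(F\circ U_\theta)\,H\,d\theta+o(1),\qquad L\to\infty .
$$
The translations in $x$ are mixing, so the left side tends to $\bE\,FH$. The resulting identity extends to all $F\in L^2(\mu)$. For $F=H$ it reads $\int_I\|H\circ U_\theta-H\|^2d\theta=0$. Thus for some $\theta$ the function $H$ is invariant under $U_\theta^2=B_\theta^4$, and it is constant by Lemma \ref{Lerg}. This establishes our second result.

\begin{theorem}\label{th2}
For every $\beta>0$ the action of the space-time translations on $(\Omega,\mu)$ is mixing of all orders: (\ref{mix}) holds for all $r$ and all $F_j\in L^\infty(\mu)$. In particular the SG flow on the line is mixing, and hence ergodic, with respect to the Gibbs measure.
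\end{theorem}

\noindent{\it Remarks}
\begin{enumerate}
\item The constants in Theorem \ref{th1} can be checked in two limits. As $\beta\to0$ we have $\Lambda(\beta,0)\to4\pi$, and (\ref{phase}) is asymptotic to $1/\beta$, the value for the free wave equation. As $\beta\to\infty$, a formal Laplace approximation gives $v\approx\tanh\theta$ and $\int\rho\,d\theta\approx8\sqrt{\beta/\pi}\,e^{-8\beta}$. This is the density of the ideal gas of kinks and antikinks \cite{CKBT}.
\item The functions $\partial_x(B_\theta u)$ are conserved densities which are odd under $u\mapsto-u$. They are not local, but by (\ref{sync}) they depend exponentially weakly on distant data. Formula (\ref{split}) shows that they account for all the ballistic transport of charge. For the quantum model, the existence of unknown odd conservation laws was inferred from the Drude weight in \cite{NKT}.
\item We have treated the Gibbs measures with zero mean density of charge. We have not checked directly that (\ref{rhov}) solves the integral equations of \cite{KB}, and we do not prove the predictions of \cite{DKDB} on large deviations. Nonzero mean density and large deviations both seem to require generalized Gibbs measures.
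\end{enumerate}

\end{document}
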